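\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb,mathtools}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\setlist[enumerate]{label=(\roman*),leftmargin=2.2em}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PF}{\mathrm{PF}}

\title[P\'olya frequency functions of finite order]
{A local characterization of P\'olya frequency functions of finite order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fix $p\geq2$, and let $\PF_p$ be the class of nonzero integrable functions $\Lambda$ for which every minor of order at most $p$ of the kernel $\Lambda(x-y)$ is nonnegative. Schoenberg described this class for $p=2$ and $p=\infty$ in 1951, and Weinberger did so for $p=3$. We describe it for every $p$, with no regularity assumption. Apart from an explicit family of convolutions of exponentials, $\Lambda\in\PF_p$ if and only if the recursion
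$$
  \tau_0=1,\qquad \tau_1=\Lambda,\qquad
  \tau_{k+1}=-\frac{\tau_k^2}{\tau_{k-1}}\,(\log\tau_k)''
$$
produces log-concave functions $\tau_1,\dots,\tau_{p-1}$, of which the first $p-2$ are continuous. We also invert the recursion: $\tau_{p-1}$ can be any integrable log-concave function, and together with finitely many decay rates it determines $\Lambda$. This parametrizes $\PF_p$.

Theorems of Schoenberg, Karlin, and Weinberger follow as special cases. We further obtain the optimal interior regularity of $\PF_p$ functions, show that $\cos^{p-2}x$ is extremal among those with compact support, and determine the maps $\Lambda\mapsto F\circ\Lambda$ that preserve $\PF_p$ for each $p\geq3$.
\end{abstract}

\maketitle

\section{Introduction}

Let $p\geq2$ be an integer. A measurable function $\Lambda:\R\to\R$ with $0<\int\Lambda<\infty$ is a \emph{P\'olya frequency function of order $p$}, written $\Lambda\in\PF_p$, if
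\begin{equation}\label{eq:pf}
  \det\bigl[\Lambda(x_i-y_j)\bigr]_{i,j=1}^r\geq0
  \qquad(1\leq r\leq p,\ x_1<\dots<x_r,\ y_1<\dots<y_r).
\end{equation}
We put $\PF_\infty:=\bigcap_p\PF_p$. The problem of describing these classes goes back to Schoenberg \cite{Schoenberg51,Schoenberg55}. They govern the variation diminishing properties of convolution, and they occur in statistics, approximation theory, and random matrix theory; see \cite{Karlin,BGKP,FKK}.

Both extreme cases were settled in \cite{Schoenberg51}. The class $\PF_2$ consists of the integrable log-concave functions. For $\PF_\infty$, the basic examples are the one-sided exponentials $h_\lambda(x):=e^{-\lambda x}\mathbf 1_{\{\lambda x>0\}}$ with $\lambda\neq0$, and their convolutions
\begin{equation}\label{eq:hw}
  c\,(h_{\lambda_1}*\dots*h_{\lambda_r})(x-x_0),\qquad c>0,\quad x_0\in\R,\quad r\geq1.
\end{equation}
After \cite{HW}, we call \eqref{eq:hw} a \emph{Hirschman--Widder function} with \emph{rates} $\lambda_1,\dots,\lambda_r$. Schoenberg proved that every member of $\PF_\infty$ is a limit of such functions, and parametrized the class by means of the Laplace transform.

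The intermediate classes are much larger. The functions
\begin{equation}\label{eq:examples}
  x^\gamma e^{-x}\,\mathbf 1_{\{x>0\}}
  \qquad\text{and}\qquad
  \cos^\gamma x\;\mathbf 1_{\{|x|<\pi/2\}}
\end{equation}
belong to $\PF_p$ for all real $\gamma\geq p-2$, by theorems of Karlin \cite{Karlin64} and Schoenberg \cite{Schoenberg55}. Exact orders are known for these two families \cite{Schoenberg55,Khare} and for kernels attached to stable laws \cite{SimonStable}. The de Bruijn--Newman kernel was recently shown to fail at order five \cite{Michalowski}.

General results are scarce. Karlin's differential criterion \cite{Karlin} gives a sufficient condition for smooth positive functions, in terms of strict inequalities. Weinberger \cite{Weinberger} characterized $\PF_3$ in 1983. Khare \cite{Khare} showed that, under mild hypotheses, it is enough to take $r=p$ in \eqref{eq:pf}, which still leaves an inequality in $2p$ variables. To our knowledge, neither a local characterization nor a parametrization of $\PF_p$ has been found for any finite $p\geq4$. The absence of such a description is pointed out in \cite[Section~1]{SimonCauchy} and \cite[Section~2]{FKK}.

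Our starting point is the recent solution of a different fixed-order problem. Bouthat and Guillot \cite{BG} characterized the entrywise positivity preservers of $n\times n$ matrices with positive entries. Their method is to perturb a function until Karlin's strict criterion applies, to climb through the orders one at a time, and to remove smoothness by convolution. We carry this method from positive semidefinite Hankel kernels over to totally nonnegative Toeplitz kernels.

\subsection*{Main results}

In this paper, a function $\tau$ on $\R$ is \emph{log-concave} if it is positive with concave logarithm on a nonempty open interval, and vanishes elsewhere. Schoenberg's description of $\PF_2$ leaves some freedom in the values at the endpoints of this interval; we always take them to be zero. We put $\log0:=-\infty$ and write $D$ for the distributional derivative.

A \emph{Toda chain of length $n$} is a sequence of log-concave functions $\tau_1,\dots,\tau_n$, positive exactly on intervals $I_1\supset\dots\supset I_n$, such that for $1\leq k<n$ the function $\tau_k$ is continuous on $\R$ and
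\begin{equation}\label{eq:chain}
  -D^2\log\tau_k=\frac{\tau_{k-1}\tau_{k+1}}{\tau_k^2}\quad\text{on }I_k,
  \qquad\text{where }\tau_0:=1.
\end{equation}
Equation \eqref{eq:chain} computes each term from the two before it, so a chain is determined by $\tau_1$. Whether a given function starts a chain is thus decided by $n$ concavity tests in one variable, together with continuity.

\begin{theorem}\label{thm:main}
Fix $p\geq2$, and let $\Lambda$ be integrable and log-concave. Then $\Lambda\in\PF_p$ if and only if one of the following holds.
\begin{enumerate}
\item\label{item:chain} $\Lambda$ is the first term of a Toda chain of length $p-1$.
\item\label{item:hw} $\Lambda$ is a Hirschman--Widder function with at most $p-2$ positive rates and at most $p-2$ negative rates, counted with multiplicity.
\end{enumerate}
No function satisfies both conditions.
\end{theorem}

The second theorem lists all the functions of type \ref{item:chain}. For a log-concave $\tau$, define the decay rates
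\[
  R^\pm(\tau):=\lim_{x\to\pm\infty}\frac{-\log\tau(x)}{|x|}\in(-\infty,\infty].
\]
Both are positive exactly when $\tau$ is integrable. We say that a Toda chain \emph{has exponents $(\mu^+,\mu^-)$} if
\begin{equation}\label{eq:exponents}
  0<\mu_1^\pm\leq\dots\leq\mu_n^\pm\leq\infty
\end{equation}
and $R^\pm(\tau_k)=\mu_1^\pm+\dots+\mu_k^\pm$ for $1\leq k\leq n$. These conditions determine the exponents when they exist.

\begin{theorem}\label{thm:param}
Fix $p\geq2$ and put $n=p-1$. Every Toda chain with an integrable first term has exponents. The map
\[
  \Lambda\longmapsto(\tau_n,\mu^+,\mu^-)
\]
is a bijection from the functions of type \ref{item:chain} in $\PF_p$ onto the triples $(\varphi,\mu^+,\mu^-)$ in which $\varphi$ is an integrable log-concave function, $\mu^\pm$ satisfy \eqref{eq:exponents}, and
\[
  \mu_1^\pm+\dots+\mu_n^\pm=R^\pm(\varphi).
\]
\end{theorem}

\begin{remark}
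Suppose that a function of type \ref{item:chain} is a Hirschman--Widder function with distinct rates. By the Cauchy--Binet formula, $\mu^+$ then lists its $n$ smallest positive rates, padded with $\infty$ if there are too few. So the first $p-1$ poles of the Laplace transform on each side survive as parameters at order $p$. The rest of Schoenberg's data is replaced by one arbitrary log-concave function.
\end{remark}

The main obstacle to the method of \cite{BG} is that $\PF_p$ is not convex. In \cite{BG}, weak inequalities are made strict by adding a small multiple of a fixed function. Here the inequalities are nonlinear, and $\Lambda$ may vanish on a half-line. We therefore perturb the \emph{last} term of the chain and recover the other terms by solving a boundary value problem. A maximum principle keeps the solution close to the original chain.

Maximum principles for Toda systems, and existence and uniqueness theorems for their complete solutions, are familiar from the theory of cyclic Higgs bundles \cite{DaiLi,LiMochizuki}. We prove the one-dimensional statements that we need. Theorem~\ref{thm:param} also has a finite-dimensional relative in Rietsch's parametrization of totally nonnegative unipotent Toeplitz matrices by their corner minors \cite{Rietsch}.

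Section~\ref{sec:prelim} recalls Karlin's criterion and its link with the Toda equations. Section~\ref{sec:chains} develops the theory of Toda chains, and Section~\ref{sec:proofs} proves the two theorems. Classical results are recovered in Section~\ref{sec:classical}. Section~\ref{sec:applications} treats regularity, an extremal problem, and the preservers of $\PF_p$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Karlin's criterion and the Toda equations}

For a smooth function $f$, put $T_0(f):=1$ and
\[
  T_k(f):=\det\bigl[(-1)^jf^{(i+j)}\bigr]_{i,j=0}^{k-1}.
\]
Up to sign, this is the Wronskian of $f,f',\dots,f^{(k-1)}$. The next lemma is \cite[Chapter~2, Theorem~2.6]{Karlin} for the kernel $f(x-y)$.

\begin{lemma}[Karlin's criterion]\label{lem:karlin}
Let $f\in C^\infty(-L,L)$ satisfy $T_k(f)>0$ for $1\leq k\leq p$. Then $\det[f(x_i-y_j)]_{i,j=1}^r>0$ for all $r\leq p$ and all strictly increasing tuples $(x_i)$, $(y_j)$ in $(-L/2,L/2)$.
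\end{lemma}

The Desnanot--Jacobi identity gives the classical relation
\begin{equation}\label{eq:jacobi}
  T_{k-1}T_{k+1}=(T_k')^2-T_kT_k''.
\end{equation}
For functions $u=(u_1,\dots,u_n)$ with values in $[-\infty,\infty)$, we set $u_0:=0$ and, wherever $u_k$ is finite,
\[
  a_k(u):=\exp(u_{k-1}-2u_k+u_{k+1}),\qquad 1\leq k<n.
\]
A \emph{finite solution of length $n$} on an interval is a family $u$ of finite, continuous, concave functions satisfying
\begin{equation}\label{eq:toda}
  -u_k''=a_k(u),\qquad 1\leq k<n.
\end{equation}
If $f=e^{u_1}$ is smooth, then \eqref{eq:jacobi} and induction show that
\begin{equation}\label{eq:identify}
  T_k(f)=e^{u_k}\quad(k\leq n),\qquad T_{n+1}(f)=-u_n''\,e^{2u_n-u_{n-1}}.
\end{equation}
For a Toda chain we always write $\phi_k:=\log\tau_k$ and $I_0:=\R$. Then \eqref{eq:chain} reads $-\phi_k''=a_k(\phi)$ on $I_k$. An initial segment of a chain is again a chain.

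\subsection{Two explicit chains}\label{sec:explicit}

Let $\gamma\geq n-1$ and $e_k:=k(\gamma+1-k)$. Define $c_0=c_1=1$ and $c_{k-1}c_{k+1}=e_kc_k^2$. Since $e_{k-1}-2e_k+e_{k+1}=-2$, the functions
\begin{equation}\label{eq:explicit}
  \tau_k=c_kx^{e_k}e^{-kx}\ \text{ on }(0,\infty),
  \qquad
  \tau_k=c_k\cos^{e_k}x\ \text{ on }(-\tfrac\pi2,\tfrac\pi2)
\end{equation}
form two Toda chains of length $n$. Further chains are obtained from the symmetries
\begin{equation}\label{eq:symmetry}
  \tau_k(x)\longmapsto c^k|\omega|^{k(k-1)}\tau_k(\omega x+x_0),\qquad c>0,\ \omega\neq0.
\end{equation}

\subsection{Smoothing and limits}

The following use of the Gaussian is standard.

\begin{lemma}\label{lem:gauss}
Let $\Lambda\in\PF_p$, let $g$ be a centered Gaussian density, and put $f=g*\Lambda*g$. Then $T_k(f)>0$ on $\R$ for $k\leq p$. Hence $(\log T_k(f))_{k=1}^{p-1}$ is a finite solution on $\R$.
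\end{lemma}

\begin{proof}
Two applications of the Cauchy--Binet formula express $T_k(f)(x)$ as the integral of
\[
  \det\bigl[g^{(i)}(x-s_l)\bigr]\,\det\bigl[\Lambda(s_l-t_m)\bigr]\,\det\bigl[(-1)^jg^{(j)}(t_m)\bigr]
\]
over $s_1<\dots<s_k$ and $t_1<\dots<t_k$. The outer factors are positive multiples of Vandermonde determinants, and the middle factor is nonnegative. So $T_k(f)$ is either everywhere positive or identically zero. In the second case the real-analytic functions $f,\dots,f^{(k-1)}$ are linearly dependent. Taking Fourier transforms gives $f=0$, which is false. The last assertion follows from \eqref{eq:jacobi}.
\end{proof}

We use two elementary facts about sequences of concave functions $u^j$. If $e^{u^j}$ is locally uniformly bounded, then a subsequence converges almost everywhere, either to zero or to a log-concave function. If $e^{u^j}\to\tau$ almost everywhere, where $\tau$ is log-concave with interval $I$, then $e^{u^j}$ is locally uniformly bounded on $\R$ and converges locally uniformly off $\partial I$. In that case the slopes of $u^j$ are locally uniformly bounded on $I$, and converge wherever $\log\tau$ is differentiable.

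\section{The structure of Toda chains}\label{sec:chains}

\subsection{Comparison and the Dirichlet problem}

\begin{lemma}[Comparison]\label{lem:comparison}
Let $v_k,w_k:[A,B]\to[-\infty,\infty)$ be concave for $1\leq k\leq n$, with $v_n\leq w_n$. For each $k<n$, put $U_k:=\{v_k>-\infty\}$ and suppose that
\begin{enumerate}
\item $e^{v_k}$ and $e^{w_k}$ are continuous, and $w_k$ is finite on $\overline{U_k}$;
\item $v_k\leq w_k$ at $A$ and at $B$;
\item $-D^2v_k\leq a_k(v)$ and $-D^2w_k\geq a_k(w)$ on $U_k\cap(A,B)$.
\end{enumerate}
Then $v_k\leq w_k$ for every $k$.
\end{lemma}

\begin{proof}
Suppose not. By (i), the quotient $(v_k-w_k)/(k(n-k))$ attains a maximum $\theta>0$ over all $k<n$ and $x\in\overline{U_k}$. Fix a maximizing index $k$ and a maximizing point $x_0$. By (ii), $x_0\in U_k\cap(A,B)$. We have $v_i\leq w_i+\theta i(n-i)$ on $[A,B]$ for $0\leq i\leq n$, while $v_k\geq w_k+\theta k(n-k)-\theta$ near $x_0$. The second difference of $i(n-i)$ is $-2$, so $a_k(v)\leq a_k(w)$ near $x_0$. By (iii), $v_k-w_k$ is convex there, and hence constant. The maximizing points for the index $k$ therefore form a nonempty open and closed subset of $[A,B]$ that misses $A$. This is impossible.
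\end{proof}

\begin{corollary}\label{cor:barrier}
Let $u$ be a finite solution of length $n$ on a compact interval $J$, with $e^{u_n}\geq M>0$. Then $e^{u_k}\geq cM^{k/n}$ on the middle third of $J$ for all $k$, where $c>0$ depends only on $n$ and $|J|$.
\end{corollary}

\begin{proof}
The cosine chain in \eqref{eq:explicit} with $\gamma=n-1$ has a constant last term. Use \eqref{eq:symmetry} to move it to $J$ and to make that constant equal to $M$. Then apply Lemma~\ref{lem:comparison}.
\end{proof}

\begin{lemma}\label{lem:dirichlet}
Let $u_n$ be finite, continuous, and concave on $[A,B]$. Then $u_n$ is the last term of a finite solution in which $u_1,\dots,u_{n-1}$ take any prescribed real values at $A$ and $B$.
\end{lemma}

\begin{proof}
Let $\mathsf C$ be the tridiagonal matrix of size $n-1$ with $2$ on the diagonal and $-1$ next to it. It is positive definite. Write $\mathbf u=(u_1,\dots,u_{n-1})^\top$ and $\mathbf a=(a_k(u))_{k<n}$. The functional
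\[
  \int_A^B\Bigl(\tfrac12(\mathbf u')^\top\mathsf C\,\mathbf u'+\sum_{k<n}a_k(u)\Bigr)\,dx
\]
is convex, continuous, and coercive on the affine subspace of $H^1$ given by the boundary values. It therefore has a minimizer. The Euler--Lagrange equation is $\mathsf C(\mathbf u''+\mathbf a)=0$, which is \eqref{eq:toda}.
\end{proof}

\subsection{Supports and terminating chains}

Let $W^r(U)$ denote the functions on $U$ whose distributional derivatives of order at most $r$ are locally bounded.

\begin{lemma}\label{lem:shape}
Let $\tau_1,\dots,\tau_n$ be a Toda chain, with $I_n=(\alpha,\beta)$.
\begin{enumerate}
\item If $0\leq m<n$, $U\subset I_m$ is open, and $\tau_{m+1}\in W^r(U)$, then $\tau_1\in W^{r+2m}(U)$.
\item If $m\geq1$ and $\phi_m$ is affine on a half-line $U\subset I_m$, then $P(D)\tau_1=0$ on $U$ for a monic polynomial $P$ of degree $m$ with only real roots.
\item If $\beta<\infty$, there is an $m$ with $0\leq m<n$ such that $\sup I_k=\infty$ for $k\leq m$ and $\sup I_k=\beta$ for $k>m$. Moreover, $\phi_m$ is affine on $(\beta,\infty)$.
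\end{enumerate}
The mirror image of {\rm(iii)} holds at $\alpha$.
\end{lemma}

\begin{proof}
(i) Let $m\geq1$. If $\phi_1,\dots,\phi_m$ lie in $W^s(U)$ for some $s\leq r$, then the first $m$ equations place them in $W^{s+2}(U)$. Starting from $s=0$, we reach $\tau_m\in W^{r+2}(U)$. Now repeat with $m-1$ in place of $m$.

(ii) By (i), $f=\tau_1$ is smooth on $U$. By \eqref{eq:identify}, $T_1(f),\dots,T_m(f)$ are positive there and $T_{m+1}(f)=0$. Hence $f^{(m)}$ is a constant linear combination of $f,\dots,f^{(m-1)}$. This gives $P$, and these $m$ functions span the solutions of $P(D)y=0$. Their successive Wronskians do not vanish, so by Rolle's theorem a nonzero solution has at most $m-1$ zeros in $U$. Thus $P$ has no nonreal root.

(iii) Let $m$ be the largest index with $\sup I_m>\beta$. There is nothing to prove if $m=0$. Otherwise $\tau_{m+1}=0$ on $(\beta,\sup I_m)$, so $\phi_m$ is affine there. The continuity of $\tau_m$ forces $\sup I_m=\infty$.
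\end{proof}

\begin{proposition}\label{prop:terminal}
Let $\tau_1,\dots,\tau_k$ be a Toda chain with $\tau_1$ integrable. Suppose that, on each side of some point $x_0$, the function $\phi_k$ is either affine or identically $-\infty$. Then $\tau_1$ is a Hirschman--Widder function with at most $k$ rates of each sign.
\end{proposition}

\begin{proof}
By symmetry, assume that $x_0=0$ and $I_k\supset(0,\infty)$. Let $m$ be the number of indices $1\leq i\leq k$ with $I_i=\R$. By Lemma~\ref{lem:shape}, the other intervals equal $(0,\infty)$. The same lemma gives monic real-rooted polynomials $P_+$ and $P_-$, of degrees $k$ and $m$, with $P_\pm(D)\tau_1=0$ for $\pm x>0$. We claim that
\begin{equation}\label{eq:junction}
  \tau_1\in W^{k+m-1}(\R).
\end{equation}
If $m=k$, then $\tau_k\in W^1(\R)$ and Lemma~\ref{lem:shape}(i) applies. Let $m<k$. By \eqref{eq:identify}, each $\tau_i$ agrees on $(0,\infty)$ with an entire function. Let $\nu_i$ be its order of vanishing at $0$. Then $\nu_m=\nu_k=0$, and continuity gives $\nu_i>0$ for $m<i<k$. For these $i$ we have $-\phi_i''\sim\nu_i/x^2$ as $x\to0^+$, so $\nu_{i-1}-2\nu_i+\nu_{i+1}=-2$. Hence $\nu_i=(i-m)(k-i)$ for $m\leq i\leq k$. In particular $\tau_{m+1}\in W^{k-m-1}(\R)$, and Lemma~\ref{lem:shape}(i) again gives \eqref{eq:junction}.

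The polynomial $P=P_+P_-$ has degree $k+m$, so \eqref{eq:junction} shows that $P(D)\tau_1=c\,\delta_0$. Thus $P(i\xi)\widehat{\tau_1}(\xi)=c$ for all real $\xi$. Here $c\neq0$ because $\tau_1\neq0$, and so $P(0)\neq0$. Since $\widehat{h_\lambda}(\xi)=\pm(\lambda+i\xi)^{-1}$, the function $\tau_1$ has the form \eqref{eq:hw}. By partial fractions, the number of its positive rates is the least order of a constant-coefficient equation that it satisfies on $(0,\infty)$. This is at most $k$, and likewise for the negative rates.
\end{proof}

\subsection{Passing to the limit}

The next result is the inductive step in both main theorems.

\begin{proposition}\label{prop:limit}
Let $k\geq1$, and let $u^j$ be finite solutions of length $k+1$ on intervals that exhaust $\R$. Suppose that $e^{u_i^j}\to\tau_i$ almost everywhere for $i\leq k$, where $\tau_1,\dots,\tau_k$ is a Toda chain. Put $f_j:=e^{u^j_{k+1}}$. Along a subsequence, one of the following holds.
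\begin{enumerate}[label={\rm(\alph*)}]
\item $f_j\to\tau_{k+1}$ almost everywhere, and $\tau_1,\dots,\tau_{k+1}$ is a Toda chain.
\item $f_j\to0$ almost everywhere, and on each side of some point the function $\phi_k$ is either affine or identically $-\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first show that $\tau_k$ is continuous at any finite endpoint of $I_k$ near which $(f_j)$ is uniformly bounded. Consider a left endpoint $\alpha$, and write $v=u^j_k$. On a small interval $[\alpha-\eta,x_1]$ with $x_1\in I_k$, we have $0\leq-v''\leq Ce^{-2v}$ with $C$ independent of $j$. So $(v')^2-Ce^{-2v}$ is nondecreasing as long as $v'\geq0$. Start at a point $x$ with $v'(x)>0$, and move right until $x_1$ or a zero of $v'$ is reached. This gives
\[
  v'(x)^2\leq Ce^{-2v(x)}+v'(x_1)^2 .
\]
Both $e^v$ and $v'(x_1)$ are bounded uniformly in $j$. Hence $(e^v)'\leq C'$ on the interval. In the limit, $\tau_k(x)\leq C'(x-\alpha)$ for $\alpha<x<x_1$, as required.

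Suppose that $(f_j)$ is locally uniformly bounded. Then $\tau_k$ is continuous. Pass to a subsequence with $f_j\to f$ almost everywhere. By dominated convergence, \eqref{eq:chain} holds with $f$ in place of $\tau_{k+1}$. If $f=0$, then $\phi_k$ is affine on $I_k$, continuity forces $I_k=\R$, and (b) holds. Otherwise $f$ is log-concave. Corollary~\ref{cor:barrier} shows that $\tau_k>0$ wherever $f>0$, so (a) holds.

In the remaining case, we may assume that $f_j(x_j)\to\infty$ and $x_j\to x_0$. We claim that $f_j\to0$ locally uniformly off $x_0$. If not, then along a subsequence $f_j(x_j')\geq c>0$ with $x_j'\to x_0'\neq x_0$. By log-concavity, $f_j\to\infty$ uniformly on an interval between $x_0$ and $x_0'$. By Corollary~\ref{cor:barrier}, this contradicts the local boundedness of $e^{u_k^j}$. The claim implies that $\phi_k$ is affine on each component of $I_k\setminus\{x_0\}$ and that $\tau_k$ is continuous off $x_0$. So $I_k$ has no finite endpoint other than $x_0$, and (b) holds.
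\end{proof}

\subsection{Behavior at infinity}

Once $a_k$ has become small enough, little of its mass remains.

\begin{lemma}\label{lem:tail}
Let $u$ be a finite solution on $[x_1,L)$, where $L\leq\infty$, and let $a=a_k(u)$. If $x_1<x<L$ and
\[
  a(x)\leq\min\Bigl\{\frac{a(x_1)}4,\ \frac1{16(x-x_1)^2}\Bigr\},
\]
then $\int_x^La\leq\sqrt{a(x)}$.
\end{lemma}

\begin{proof}
The function $h=a^{-1/2}$ is locally absolutely continuous, with $h(x)\geq2h(x_1)$ and $h(x)\geq4(x-x_1)$. Let $y$ be the last point of $[x_1,x]$ at which $h(y)=h(x)/2$. Then $h(x)-h(y)\geq2(x-y)$, so there is a $z\in(y,x)$ with $h'(z)\geq2$ and $h(z)\geq h(x)/2$. Put $b=\log a$ and $\kappa=-b'(z)$. Then $\kappa\geq4\sqrt{a(z)}$.

The function $b+2u_k=u_{k-1}+u_{k+1}$ is concave. Hence $b'(t)\leq-\kappa+2A(t)$ for almost all $t>z$, where $A(t):=\int_z^ta$. As long as $A\leq\kappa/4$, we get $a(t)\leq a(z)e^{-\kappa(t-z)/2}$, and therefore $A(t)\leq2a(z)/\kappa\leq\kappa/8$. By continuity this holds for all $t<L$. Finally, $2a(z)/\kappa\leq\frac12\sqrt{a(z)}\leq\sqrt{a(x)}$.
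\end{proof}

\begin{proposition}\label{prop:infinity}
Let $\tau_1,\dots,\tau_n$ be a Toda chain with $I_n=(\alpha,\beta)$, and put $S_k:=R^+(\tau_k)$. There is an $m$ with $0\leq m\leq n$ such that $S_k<\infty$ exactly for $k\leq m$, and the sequence $0=S_0,S_1,\dots,S_m$ is convex. If $\beta<\infty$, then $m$ is the index in Lemma~\ref{lem:shape}{\rm(iii)}. If $\beta=\infty$ and $m<k\leq n$, then
\begin{equation}\label{eq:ratio}
  \frac{\phi_k(x)}{\phi_n(x)}\longrightarrow\frac{k-m}{n-m}
\end{equation}
as $x\to\infty$ outside a set of finite measure.
\end{proposition}

\begin{proof}
First let $\beta=\infty$, and assume that $0\in I_n$. Put $N(x):=x+\max_k|\phi_k(x)|$. For $k<n$, add an affine function to $-\phi_k$ to obtain a convex $g$ with $g,g'\geq1$ on $[0,\infty)$. The functions $g'/g^2$ and $g''/(g')^2$ are integrable, so $g''\leq g^4$ outside a set of finite measure. Thus, outside such a set $E$, we have $\log a_k(\phi)\leq C\log N$ for all $k<n$ and all large $x$. Let $(s_k)_{k=0}^n$ be any limit point of $(-\phi_k/N)_{k=0}^n$ as $x\to\infty$ outside $E$. Then $(s_k)$ is convex and $s_0=0$.

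If all $S_k$ are finite, then $(s_k)$ is a positive multiple of $(S_k)$, which is therefore convex. Otherwise $N(x)/x\to\infty$. Then $s_k\geq0$ and $\max_ks_k=1$, so convexity gives $s_n=1$ and $S_n=\infty$. Applying these two conclusions to the initial segments of the chain proves the first assertion.

Now let $m<n$. We have $s_m=0$ and $s_n=1$. For $m<k<n$, the function $a_k(\phi)=-\phi_k''$ is not integrable at infinity. By Lemma~\ref{lem:tail}, it exceeds $1/(16x^2)$ for all large $x$. Hence $s_{k-1}-2s_k+s_{k+1}=0$, and $s_k=(k-m)/(n-m)$. As the limit point was arbitrary, \eqref{eq:ratio} follows.

If $\beta<\infty$, take $m$ from Lemma~\ref{lem:shape}(iii). Then $S_m<\infty$, and $S_k=\infty$ for $k>m$. Apply the first case to $\tau_1,\dots,\tau_m$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

For $p=2$, both theorems restate Schoenberg's description of $\PF_2$. We assume from now on that $n=p-1\geq2$.

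\subsection{The characterization}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\Lambda\in\PF_p$. Lemma~\ref{lem:gauss}, with variances tending to zero, gives finite solutions $u^j$ of length $n$ such that $e^{u_1^j}\to\Lambda$ almost everywhere. Apply Proposition~\ref{prop:limit} for $k=1,2,\dots,n-1$ in turn. If (a) occurs each time, then \ref{item:chain} holds. If (b) occurs for some $k\leq p-2$, then Proposition~\ref{prop:terminal} gives \ref{item:hw}.

A function of type \ref{item:hw} lies in $\PF_\infty$. On each side of $x_0$ it satisfies a constant-coefficient equation of order less than $n$, so $T_n(\Lambda)=0$ off $x_0$. By \eqref{eq:identify}, it is not of type \ref{item:chain}.

It remains to show that \ref{item:chain} implies $\Lambda\in\PF_p$. We may assume that $0\in I_n=(\alpha,\beta)$. Fix nodes as in \eqref{eq:pf}. Choose $L$ so that $(-L/2,L/2)$ contains the nodes and the finite endpoints of $I_n$. We shall trap a function satisfying Karlin's criterion between $\Lambda$ and a nearby barrier.

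\emph{Step 1: a strict supersolution.} Given $\delta>0$ and $1-\delta<\omega<1$, put
\[
  \psi_k(x):=\phi_k(\omega x)+k(k-1)\log\omega+k\delta(L^2+2-x^2).
\]
By concavity, $\phi_k(x)\leq\phi_k(\omega x)+C(1-\omega)|x|$, where $C$ bounds the one-sided slopes at $0$. We may therefore take $\omega$ so close to $1$ that $\psi_k\geq\phi_k+\delta$ on $[-L,L]$ for $1\leq k\leq n$. The function $\psi_k$ is finite on $\omega^{-1}I_k\supset\overline{I_k}$, and on that interval
\begin{equation}\label{eq:strict}
  -D^2\psi_k=a_k(\psi)+2k\delta,\qquad k<n.
\end{equation}

\emph{Step 2: a finite supersolution.} Suppose that $\beta<\infty$, and let $m$ be as in Lemma~\ref{lem:shape}(iii). For a large constant $M$, define
\[
  w_k(x):=\psi_k(\beta)-3^kM\bigl((x-\beta)+(x-\beta)^2\bigr),
  \qquad k>m,\quad\beta\leq x\leq L.
\]
Make the corresponding definition on $[-L,\alpha]$ if $\alpha>-\infty$, and put $w_k:=\psi_k$ in all other cases. For large $M$, the slope of $w_k$ decreases across each junction. So the $w_k$ are finite, continuous, and concave on $[-L,L]$, and $w_k\geq\phi_k+\delta$. We claim that, for large $M$,
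\begin{equation}\label{eq:super}
  -D^2w_k\geq a_k(w)\quad\text{on }(-L,L),\qquad k<n.
\end{equation}
By concavity, \eqref{eq:strict}, and symmetry, it suffices to check this on $(\beta,L)$. For $k<m$, it follows from \eqref{eq:strict}. For $k>m$, both $w_{k-1}$ and $w_{k+1}-2w_k$ are bounded above independently of $M$, whereas $-w_k''=2\cdot3^kM$. Finally, let $k=m\geq1$. The function $\psi_{m+1}$ is finite and Lipschitz on some interval $[\beta,\beta+\eta]$. For large $M$ we have $w_{m+1}\leq\psi_{m+1}$ there, so $a_m(w)\leq a_m(\psi)$. On $[\beta+\eta,L]$, we have $a_m(w)\leq2m\delta$ for large $M$. In both cases \eqref{eq:strict} gives \eqref{eq:super}.

\emph{Step 3: Karlin's criterion.} Choose a smooth $u_n$ on $[-L,L]$ with $u_n''<0$ and $w_n-\delta\leq u_n\leq w_n$. By Lemma~\ref{lem:dirichlet}, it is the last term of a finite solution $u$ with $u_k(\pm L)=w_k(\pm L)$ for $k<n$. Apply Lemma~\ref{lem:comparison} to the pairs $(\phi,u)$ and $(u,w)$. The first application uses the continuity of $\tau_1,\dots,\tau_{n-1}$. We obtain
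\begin{equation}\label{eq:sandwich}
  \Lambda\leq f:=e^{u_1}\leq e^{w_1}\quad\text{on }[-L,L].
\end{equation}
The function $f$ is smooth, by the argument for Lemma~\ref{lem:shape}(i). By \eqref{eq:identify}, $T_k(f)>0$ for $k\leq n+1=p$. Lemma~\ref{lem:karlin} now gives $\det[f(x_i-y_j)]>0$.

Let $\delta\to0$. Where $w_1=\psi_1$, the continuity of $\Lambda$ gives $e^{w_1}\to\Lambda$. If $w_1$ was modified on $[\beta,L]$, then $\Lambda$ vanishes there and $e^{w_1}\leq e^{\psi_1(\beta)}\to\Lambda(\beta)=0$. The same holds on $[-L,\alpha]$. By \eqref{eq:sandwich}, $f\to\Lambda$ pointwise, and \eqref{eq:pf} follows.
\end{proof}

\subsection{The parametrization}

\begin{proof}[Proof of Theorem~\ref{thm:param}]
If $\tau_1$ is integrable, then $R^\pm(\tau_1)>0$. Proposition~\ref{prop:infinity} and its mirror image show that the chain has exponents. In particular $R^\pm(\tau_n)>0$, so $\tau_n$ is integrable and the map is well defined. Now fix a triple $(\varphi,\mu^+,\mu^-)$, and put $S_k^\pm:=\mu_1^\pm+\dots+\mu_k^\pm$. After a translation, $\varphi(0)>0$.

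\emph{Injectivity.} Let $\phi$ and $\psi$ be the logarithms of two chains with this triple. By Proposition~\ref{prop:infinity}, they have the same intervals $I_k$. Given $\delta>0$ and $\frac12<\omega<1$, put
\[
  w_k(x):=\psi_k(\omega x)+k(k-1)\log\omega+k\delta.
\]
By \eqref{eq:symmetry}, $(e^{w_k})$ is a chain, and $w_k$ is finite on $\overline{I_k}$. Since $\varphi$ is integrable, $\psi_n(x)\leq\psi_n(\omega x)$ outside a compact set that does not depend on $\omega$. On that set we use the estimate from Step~1 above. It follows that $\phi_n=\psi_n\leq w_n$ on $\R$ when $\omega$ is close enough to $1$.

Let $x\to\infty$ outside the exceptional sets of Proposition~\ref{prop:infinity} for both chains. For each $k$, either $\phi_k(x)=-\infty$ eventually, or $\psi_k(x)\to-\infty$ and $\phi_k(x)/\psi_k(x)\to1$. Here we use the equality of the rates if $S_k^+<\infty$, and \eqref{eq:ratio} otherwise. Concavity gives $\psi_k(\omega x)\geq\omega\psi_k(x)+(1-\omega)\psi_k(0)$. Hence there are arbitrarily large $B$ with $\phi_k(B)\leq w_k(B)$ for all $k$. The same holds near $-\infty$, so Lemma~\ref{lem:comparison} gives $\phi_k\leq w_k$ on $\R$. Letting $\omega\to1$ and then $\delta\to0$ yields $\phi_k\leq\psi_k$. By symmetry, the chains coincide.

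\emph{Surjectivity.} For $j\geq1$, the function $u_n^j(x):=\sup_y(\log\varphi(y)-j|x-y|)$ is finite and concave, and it decreases to $\log\varphi$ almost everywhere. By Lemma~\ref{lem:dirichlet}, it is the last term of a finite solution $u^j$ on $[-j,j]$ with
\begin{equation}\label{eq:boundary}
  u_k^j(\pm j)=-j\min\{S_k^\pm,j\},\qquad k<n.
\end{equation}
For an upper bound, fix $\varepsilon>0$ with $\varepsilon n^2<\min\{1,S_1^+,S_1^-\}$, and put
\[
  w_k(x):=Ck(2n-k)-\varepsilon k^2\sqrt{1+x^2}.
\]
If $C\geq1$ is large, then $w_n\geq\log\varphi$ and
\[
  a_k(w)=e^{-2C-2\varepsilon\sqrt{1+x^2}}\leq\varepsilon(1+x^2)^{-3/2}\leq-w_k''.
\]
Since $w_n$ is $1$-Lipschitz, $w_n\geq u_n^j$. Also $w_k(\pm j)\geq-\varepsilon n^2j\geq u_k^j(\pm j)$ for $k<n$. So $u_k^j\leq w_k$ by Lemma~\ref{lem:comparison}. By Corollary~\ref{cor:barrier}, the $u_k^j$ are uniformly bounded below near $0$.

Along a subsequence, $e^{u_1^j}$ therefore converges to a log-concave function $\tau_1\leq e^{w_1}$, which is integrable. Apply Proposition~\ref{prop:limit} repeatedly; the lower bound excludes case (b). We obtain a Toda chain with $\tau_n=\varphi$, and $\tau_1\in\PF_p$ by Theorem~\ref{thm:main}.

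It remains to identify the exponents. We treat $+\infty$, and write $S_k=S_k^+$ and $\widetilde S_k=R^+(\tau_k)$. By concavity and \eqref{eq:boundary}, $u_k^j(x)\geq(1-x/j)u_k^j(0)-xS_k$ for $0<x<j$ and $k<n$. Hence $\widetilde S_k\leq S_k$, and equality holds for $k=0$ and $k=n$.

Call an index $0<k<n$ a \emph{corner} if $\widetilde S_k<\infty$ and $\widetilde S_{k-1}+\widetilde S_{k+1}>2\widetilde S_k$. At a corner, $a_k(\phi)$ tends to zero at least exponentially. Fix a large $x$. Then $u^j$ satisfies the hypothesis of Lemma~\ref{lem:tail} with $x_1=0$ for all large $j$, so $\int_x^ja_k(u^j)\leq1/(4x)$. Therefore
\[
  u_k^j(j)\geq u_k^j(x)+(j-x)\Bigl((u_k^j)'(x)-\frac1{4x}\Bigr).
\]
Divide by $j$ and pass to the limit. This gives
\[
  -S_k\geq\phi_k'(x)-\frac1{4x}\geq-\widetilde S_k-\frac1{4x}.
\]
Since $x$ is arbitrarily large, $\widetilde S_k=S_k$ at every corner. The last index at which $\widetilde S_k$ is finite is $0$, $n$, or a corner. Up to that index, $\widetilde S$ is affine between consecutive indices of these kinds, while $S$ is convex. Hence $S_k\leq\widetilde S_k$ for all $k$, and the proof is complete.
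\end{proof}

\section{Recovering classical theorems}\label{sec:classical}

\subsection{The critical exponent \texorpdfstring{$p-2$}{p-2}}\label{sec:critical}

Let $\gamma\geq0$, and run the recursion \eqref{eq:chain} on either function in \eqref{eq:examples}. It produces the functions \eqref{eq:explicit}. The $k$th of these is log-concave exactly when $e_k\geq0$, and is continuous exactly when $e_k>0$. So a chain of length $p-1$ exists if and only if $\gamma\geq p-2$.

Hirschman--Widder functions have unbounded support. Thus the truncated function $\cos^\gamma x$ lies in $\PF_p$ if and only if $\gamma\geq p-2$, which is Schoenberg's theorem \cite{Schoenberg55}. The function $x^\gamma e^{-x}\mathbf 1_{\{x>0\}}$ is a Hirschman--Widder function exactly when $\gamma$ is an integer. It therefore lies in $\PF_p$ if and only if $\gamma$ is an integer or $\gamma\geq p-2$. This recovers Karlin's theorem \cite{Karlin64} and Khare's converse \cite{Khare}.

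\subsection{Order three}\label{sec:three}

For $p=3$, Theorem~\ref{thm:main} says that an integrable log-concave $\Lambda$ lies in $\PF_3$ in exactly two situations. Either $\Lambda$ is exponential or zero on each side of some point, or $\Lambda$ is continuous and $(\Lambda')^2-\Lambda\Lambda''$, computed on $\{\Lambda>0\}$, is a log-concave function. This is in essence Weinberger's characterization \cite{Weinberger}.

\section{Sharp applications}\label{sec:applications}

\subsection{Optimal regularity}

\begin{corollary}\label{cor:regularity}
Let $p\geq3$ and $\Lambda\in\PF_p$. There are $-\infty\leq\alpha\leq\beta\leq\infty$ with the following properties.
\begin{enumerate}
\item On $(\alpha,\beta)$, the function $\Lambda$ is of class $C^{2p-4}$ and $\Lambda^{(2p-4)}$ is locally Lipschitz.
\item On each of $(-\infty,\alpha)$ and $(\beta,\infty)$, it is annihilated by an operator $P(D)$, where $P$ is a monic real-rooted polynomial of degree at most $p-2$.
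\end{enumerate}
In {\rm(i)}, $C^{2p-4}$ cannot be replaced by $C^{2p-3}$.
\end{corollary}

\begin{proof}
For a function of type \ref{item:hw} in Theorem~\ref{thm:main}, take $\alpha=\beta=x_0$. Otherwise take $(\alpha,\beta)=I_{p-1}$. Then $\tau_{p-1}\in W^1(I_{p-1})$, and Lemma~\ref{lem:shape} gives both properties. For optimality, use Theorem~\ref{thm:param} to prescribe $\tau_{p-1}=e^{-|x|-x^2}$. Then $T_{p-1}(\Lambda)=\tau_{p-1}$ never vanishes, which forces $(\alpha,\beta)=\R$. Since $T_{p-1}(\Lambda)$ is not $C^1$, the function $\Lambda$ is not $C^{2p-3}$.
\end{proof}

\subsection{Compact support}

Let $I$ be a bounded open interval. By Theorem~\ref{thm:param} and Proposition~\ref{prop:infinity}, the map $\Lambda\mapsto\tau_{p-1}$ is a bijection from the $\PF_p$ functions that are positive exactly on $I$ onto the log-concave functions that are positive exactly on $I$. For $I=(-\frac\pi2,\frac\pi2)$, the constants correspond to the multiples of $\cos^{p-2}x$. These are the least log-concave members of the class.

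\begin{theorem}\label{thm:cosine}
Let $p\geq3$, and let $\Lambda\in\PF_p$ be positive exactly on $I=(-\frac\pi2,\frac\pi2)$. Then $\Lambda(x)/\cos^{p-2}x$ is log-concave on $I$; that is,
\[
  -(\log\Lambda)''(x)\geq\frac{p-2}{\cos^2x},\qquad x\in I.
\]
\end{theorem}

\begin{proof}
The function $\Lambda$ starts a chain of length $n=p-1$, and $I_k=I$ for all $k$ by Lemma~\ref{lem:shape}(iii). Let $k<n$, and write $a_k=a_k(\phi)$. Since $\phi_k\to-\infty$ at $\pi/2$, the function $a_k$ is not integrable there. Lemma~\ref{lem:tail} therefore gives
\[
  a_k(x)>\min\Bigl\{\frac{a_k(x_1)}4,\ \frac1{16(x-x_1)^2}\Bigr\},\qquad -\frac\pi2<x_1<x<\frac\pi2 .
\]
As $a_k$ is unbounded near $\pi/2$, it follows that $a_k\to\infty$ there. The same holds at $-\pi/2$.

Fix $0<\omega<1$. Put $\sigma(x)=\omega^2/\cos^2(\omega x)$ and $a_k^*=k(n-k)\sigma$ for $0\leq k\leq n$. For $0<k<n$,
\[
  (\log a_k^*)''=2\sigma=2a_k^*-a_{k-1}^*-a_{k+1}^*.
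\]
The quotient $a_k/a_k^*$ attains a minimum $\theta$ over $0<k<n$ and $x\in I$. We have $-D^2\phi_i\geq\theta a_i^*$ for $0\leq i\leq n$. Thus, for a minimizing index $k$,
\[
  D^2\log(a_k/a_k^*)\leq2a_k-\theta(a_{k-1}^*+a_{k+1}^*)-2\sigma .
\]
The right side is continuous, and equals $2(\theta-1)\sigma$ at a minimizing point. If $\theta<1$, then $\log(a_k/a_k^*)$ is strictly concave near an interior minimum, which is impossible. Hence $a_1\geq a_1^*$. Let $\omega\to1$.
\end{proof}

\begin{remark}
By scaling and the Brascamp--Lieb variance inequality \cite[Theorem~4.1]{BL}, a probability density in $\PF_p$ supported in an interval of length $\ell$ has variance at most $\ell^2/(\pi^2(p-2))$. Laplace's method, applied to $\cos^{p-2}x$, shows that this is asymptotically sharp as $p\to\infty$. It quantifies Schoenberg's result that no function in $\PF_\infty$ has compact support.
\end{remark}

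\subsection{Preservers of a fixed order}

Belton, Guillot, Khare, and Putinar \cite{BGKP} proved that $\Lambda\mapsto F\circ\Lambda$ preserves $\PF_\infty$ only when $F$ is linear. At a fixed order $p$, Khare \cite{Khare} excluded the nonintegral powers below $p-2$. We determine all the preservers and find that rigidity already occurs at order four.

\begin{theorem}\label{thm:preservers}
Let $p\geq3$ and $F:[0,\infty)\to[0,\infty)$. The following are equivalent.
\begin{enumerate}
\item $F\circ\Lambda\in\PF_p$ for every $\Lambda\in\PF_p$.
\item $F\circ\Lambda\in\PF_p$ for every Hirschman--Widder function $\Lambda$.
\item $F(t)=ct^\gamma$ with $c>0$, where $\gamma\geq1$ if $p=3$, and $\gamma=1$ if $p\geq4$.
\end{enumerate}
\end{theorem}

\begin{proof}
Clearly (i) implies (ii). Assume (ii), and put $f(s)=F(e^s)$. For each real $b$, the function $F\circ(e^bh_1)$ lies in $\PF_3$. Integrability gives $F(0)=0$. Log-concavity, for all $b$, shows that $\{f>0\}$ is an interval with interior $(-\infty,s_*)$. If $s_*<b<\infty$, then $F(e^{b-|x|})$ vanishes near $0$ but not for large $|x|$, so it is not log-concave. Hence $s_*=\infty$. Each function $F\circ(e^bh_1)$ therefore jumps at $0$, and by Section~\ref{sec:three} it is a one-sided exponential. Thus $F(t)=ct^\gamma$ with $c,\gamma>0$. Applying $F$ to $h_1*h_1=xe^{-x}\mathbf 1_{\{x>0\}}$ and using Section~\ref{sec:critical} gives $\gamma\geq1$.

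Now let $p\geq4$. We use a test function from \cite{BGKP}, namely
\[
  M(x):=2e^{-|x|}-e^{-2|x|}=1-x^2+|x|^3+O(x^4).
\]
It is a Hirschman--Widder function with rates $\pm1,\pm2$. The function $M^\gamma$ belongs to $\PF_4$ and is not $C^3$ at $0$. By Corollary~\ref{cor:regularity} and evenness, it satisfies a constant-coefficient equation of order at most two on $(0,\infty)$. On that half-line,
\[
  M(x)^\gamma=2^\gamma\sum_{i\geq0}\binom\gamma i\Bigl(-\frac12\Bigr)^ie^{-(\gamma+i)x}.
\]
If $\gamma>1$, the first three coefficients are nonzero, which is a contradiction. This proves (iii).

Finally, (iii) implies (i) trivially for $p\geq4$. For $p=3$ the implication is known from the behavior of Hadamard powers of $3\times3$ matrices; see \cite{FJS}. It also follows from Section~\ref{sec:three}. The exceptional functions there are stable under powers, and if $(\Lambda,\tau_2)$ is a Toda chain, then so is $(\Lambda^\gamma,\gamma\Lambda^{2\gamma-2}\tau_2)$ for every $\gamma\geq1$.
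\end{proof}

\end{document}
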